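\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\newcommand{\ddc}{dd^c}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\title[Plurisubharmonic functions and Ricci curvature]
{A plurisubharmonic Liouville theorem and dimension estimates on K\"ahler manifolds with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a complete K\"ahler manifold of complex dimension $n$ with nonnegative Ricci curvature. We prove that a plurisubharmonic function on $X$ is constant if it is bounded above, or grows more slowly than a dimensional power of $\log r$. This settles the bounded case of a question of Ni. We also prove that a nonzero holomorphic function of polynomial growth of degree $k$ vanishes to order at most $C(n)k$. Hence these functions span a space of dimension at most $C(n)k^n$, where the exponent is optimal, and the fraction field of the ring of holomorphic functions of polynomial growth is finitely generated. No assumption is made on volume growth or on any other curvature. The proof uses a nonlinear equation whose linearization is a resolvent equation like that of Fong--Liu.
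\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(X,\omega)$ be a complete, connected, noncompact K\"ahler manifold of complex dimension $n$ with $\Ric(\omega)\geq0$. Yau \cite{Y75} proved that positive harmonic functions on $X$ are constant. Ni \cite{N98} asked for a plurisubharmonic (psh) counterpart: must a psh function of sub-logarithmic growth on $X$ be constant? See also the introduction of \cite{NT03}. He showed that a smooth function of this kind satisfies $(\ddc u)^n=0$. Constancy has been proved under stronger hypotheses. Ni--Tam \cite{NT03} assumed nonnegative bisectional curvature, G.~Liu \cite{L16} nonnegative holomorphic sectional curvature, and Ni--Niu \cite{NN20} nonnegative orthogonal bisectional and Ricci curvatures. As far as we know, the question was open under $\Ric\geq0$ alone even for bounded functions.

A second problem is to count holomorphic functions. Let $\cO_k(X)$ be the space of holomorphic functions of polynomial growth of degree at most $k$. The estimates of Colding--Minicozzi \cite{CM98} and P.~Li \cite{Li97} for harmonic functions give $\dim\cO_k(X)\leq Ck^{2n-1}$, whereas on $\C^n$ the order is $k^n$. To reach $k^n$ it suffices to bound the vanishing order by a multiple of the degree. Such multiplicity estimates go back to Mok \cite{M84,M90}, who assumed volume growth and curvature decay conditions. Sharp versions were obtained by Ni \cite{N04} and Chen--Fu--Yin--Zhu \cite{CFYZ} for nonnegative bisectional curvature, and by Liu \cite{L16} for nonnegative holomorphic sectional curvature. The sharp inequality $\ord\leq\deg$ is false under a Ricci bound. For the Taub--NUT metric on $\C^2$ \cite{LeB}, the function $z_1z_2$ grows linearly and vanishes to second order.

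To state our results, fix $o\in X$ and write $d=d(o,\cdot)$ and $B_r=B(o,r)$. For a psh function $u\not\equiv-\infty$ put
\[
 M_u(r)=\sup_{B_r}u,\qquad
 \gamma(u)=\limsup_{r\to\infty}\frac{M_u(r)}{\log r},\qquad
 \nu(u,o)=\lim_{r\to0}\frac{M_u(r)}{\log r}.
\]
Thus $\nu(u,o)$ is the Lelong number, and $\gamma(u)\in[0,\infty]$ does not depend on $o$. Let $\cO_P(X)=\bigcup_k\cO_k(X)$.

\begin{theorem}\label{thm:main}
There are constants $\alpha=\alpha(n)>0$ and $C=C(n)$ such that the following hold on every complete, connected, noncompact K\"ahler $n$-manifold $X$ with $\Ric\geq0$.
\begin{enumerate}
\item A psh function $u$ with $\limsup_{r\to\infty}M_u(r)/(\log r)^\alpha\leq0$ is constant. In particular, every psh function which is bounded above is constant.
\item Every psh function satisfies $\nu(u,x)\leq C\gamma(u)$ for all $x\in X$. In particular, $\ord_xf\leq Ck$ for $0\neq f\in\cO_k(X)$.
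\item $\dim\cO_k(X)\leq Ck^n$ for $k\geq1$. The fraction field of $\cO_P(X)$ is finitely generated over $\C$, of transcendence degree at most $n$.
\end{enumerate}
\end{theorem}

The last assertion extends to Ricci curvature a theorem of Ni \cite{N04} for bisectional curvature. Part (1) does not answer Ni's question in full, since we do not obtain $\alpha=1$. We do obtain $\alpha=1$ for continuous functions when $\cO_P(X)$ has transcendence degree $n$; see Corollary~\ref{cor:sublog}.

Theorem~\ref{thm:main} follows from a scale-invariant estimate for sublevel sets. In $\C^n$ it is a form of Skoda's integrability theorem \cite{Sk72}.

\begin{theorem}\label{thm:sublevel}
Let $X$ be as above, let $u$ be psh on $X$, and suppose that for some $r,\delta>0$,
\begin{equation}\label{eq:growth}
 u\leq M_u(r)+\delta\,(1+d^2/r^2)\quad\text{on }X.
\end{equation}
Then, with $c,C>0$ depending only on $n$,
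\[
 \operatorname{Vol}\bigl(B_r\cap\{u<M_u(r)-t\delta\}\bigr)\leq Ce^{-ct}\operatorname{Vol}(B_r)
 \qquad\text{for all }t\geq0.
\]
\end{theorem}

\textbf{Main ideas of the proof}. In their work on collapsing cscK metrics, Fong--Liu \cite[Section~8]{FL26} lift a given function by solving the resolvent equation $\Delta h=\lambda h+g$. They control the gradient of the lift by the Bochner formula, using a potential for the Ricci form in place of a curvature bound. Our argument has two similar steps, but our lift has to be $\omega$-psh. We work with the equation
\[
 (\omega+\ddc\psi)^n=e^{\lambda(\psi-v)}\omega^n,
\]
whose linearization is the resolvent equation.

Along a family $v_s=(w-\sup w+s)_+$, with $w$ an $\omega$-psh function, the Bochner formula gives $|\nabla\dot\psi|^2\leq\ddot\psi$. So $\psi$ is convex in $s$, and lies above its tangent at $s=0$. That tangent is given by the linear resolvent of $\omega$, which is controlled by the Ricci curvature alone. The convexity calculation is the one used for families of compact manifolds by Schumacher \cite{Sch12}, Berman \cite{Ber13} and P\u aun \cite{P17}. The use of convexity along truncations to prove integrability is due to Berndtsson \cite{Bo13}; see also Berndtsson--Lempert \cite{BL16}.

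The main obstacle is that, without bounded geometry, we cannot produce a complete solution on $X$, while on a bounded domain the boundary destroys the convexity. We add a penalty term which forces the solution to die out before it reaches the boundary. This needs only Laplacian comparison, but it requires nonnegative data of compact support. To obtain such data from a psh function $u$, we apply the lift twice. The first application yields a function $\rho$ comparable to $d^2$ with $\ddc\rho\leq\omega$ (Theorem~\ref{thm:hessian}). The second, applied to a truncation of $cu-\rho$, yields Theorem~\ref{thm:sublevel}.

\section{Basic facts}

Throughout, $X$ is as in Theorem~\ref{thm:main}. We write
\[
 \ddc=\sqrt{-1}\partial\bar\partial,\quad \Delta=\tr_\omega\ddc,\quad
 |\nabla f|=|\partial f|_\omega,\quad \omega_u=\omega+\ddc u,\quad |A|=\int_A\omega^n .
\]
A quasi-psh function $u$ is $\omega$-psh if $\omega_u\geq0$. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n$.

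We use Bishop--Gromov comparison, and the Laplacian comparison $\Delta d(y,\cdot)^2\leq C$ in the barrier sense. We also use the mean value inequality for nonnegative subharmonic functions and the weak Harnack inequality \cite{SC02}. The latter implies that a nonnegative superharmonic function $v$ on $B_2$ satisfies
\begin{equation}\label{eq:harnack}
 \bigl|B_1\cap\{v\leq C\inf\nolimits_{B_1}v\}\bigr|\geq\tfrac12|B_1|.
\end{equation}

For $\lambda>0$ and bounded measurable $f$, let
\[
 G_\lambda f=\int_0^\infty\lambda e^{-\lambda t}e^{t\Delta}f\,dt .
\]
Then $G_\lambda f$ is continuous and $(\lambda-\Delta)G_\lambda f=\lambda f$. The operator $G_\lambda$ is positive, and $G_\lambda1=1$ because $X$ is stochastically complete.

\begin{lemma}\label{lem:resolvent}
Let $A\subset X$ be measurable.
\begin{enumerate}
\item If $F$ is bounded and $(\lambda-\Delta)F\geq\lambda f$ as distributions, then $F\geq G_\lambda f$ almost everywhere.
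\item If $A\cap B(x,\frac12)=\emptyset$, then $G_\lambda\one_A(x)\leq C/\lambda$.
\item For $0<\tau\leq1$, we have $G_\lambda\one_A\leq\lambda\tau+C\tau^{-n}|A|/|B_1|$ on $B_1$.
\item If $A\subset B_R$, then $G_1\one_A\geq c(n,R)|A|/|B_1|$ on $B_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the function $q=(G_\lambda f-F)_+$ is bounded and satisfies $\Delta q\geq\lambda q$ by Kato's inequality. It vanishes by stochastic completeness. For the other parts we use the heat kernel bounds of Li--Yau \cite{LY86},
\[
 \frac{c\,e^{-Cd(x,y)^2/t}}{|B(x,\sqrt t)|}\leq H(x,y,t)\leq\frac{C\,e^{-cd(x,y)^2/t}}{|B(x,\sqrt t)|}.
\]
They give $\int d(x,y)^2H(x,y,t)\,\omega^n(y)\leq Ct$, which proves (2). For (3), split the time integral at $\tau$, and note that $|B(x,\sqrt t)|\geq c\tau^n|B_1|$ when $t\geq\tau$ and $x\in B_1$. For (4), keep only the times $1\leq t\leq2$.
\end{proof}

We need two results on the Monge--Amp\`ere equation, in the following special cases. The first makes no convexity assumption on the boundary.

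\begin{theorem}[{Guan--Li \cite[Theorem~1.1]{GL10}}]\label{thm:GL}
Let $\Omega\Subset X$ have smooth boundary, and let $\Theta\in C^\infty(\overline\Omega\times\R)$ be positive with $\Theta(\cdot,0)\leq1$, so that $0$ is a subsolution. Then there is $\psi\in C^\infty(\overline\Omega)$ with
\[
 \omega_\psi>0,\qquad \omega_\psi^n=\Theta(x,\psi)\,\omega^n,\qquad \psi|_{\partial\Omega}=0,\qquad\psi\geq0 .
\]
\end{theorem}

\begin{theorem}[{Savin \cite[Theorem~1.1]{Sa07}}]\label{thm:savin}
Let $\mathbb B$ be the unit ball of $\C^n$. Let $g$ be a Hermitian matrix function on $\mathbb B$ with $\frac12I\leq g\leq2I$, and let $\Phi$ be a function on $[-1,1]$ with $\Phi(0)=0$. Suppose that both have $C^2$ norm at most $K$. There is $\beta=\beta(n,K)\in(0,1)$, and for each $\eta>0$ there is $\eta'(n,K,\eta)>0$, such that every smooth solution of
\[
 \det(g_{i\bar j}+\phi_{i\bar j})=e^{\Phi(\phi)}\det(g_{i\bar j}),\qquad (g_{i\bar j}+\phi_{i\bar j})>0,\qquad|\phi|\leq\eta'
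\]
on $\mathbb B$ satisfies $\|\phi\|_{C^{2,\beta}(\frac12\mathbb B)}\leq\eta$.
\end{theorem}

Finally we recall some pluripotential theory; see \cite{BT82,GZ17} for (P1)--(P3). Let $w,\phi$ be bounded $\omega$-psh functions on $X$.
\begin{enumerate}
\item[(P1)] If $w$ has compact support in a bounded open set $D$, then $\int_D\omega_w^j\wedge\omega^{n-j}=|D|$ for $0\leq j\leq n$.
\item[(P2)] If $w$ is the largest $\omega$-psh function below a continuous function $f$, then $\omega_w^n=0$ on $\{w<f\}$.
\item[(P3)] If $w\leq\phi$, then $\one_{\{w=\phi\}}\omega_w^n\leq\one_{\{w=\phi\}}\omega_\phi^n$.
\item[(P4)] Let $w\leq f$ with $f$ continuous, let $\Omega\Subset X$, and let $\eta>0$. There is a smooth $\omega$-psh function $\tilde w$ near $\overline\Omega$ with $w-\eta\leq\tilde w\leq f$ on $\overline\Omega$.
\end{enumerate}
For (P4), B\l ocki--Ko\l odziej \cite[Theorem~2]{BK07} provide smooth functions $w_j\downarrow w$ near $\overline\Omega$ with $\ddc w_j\geq-(1+\ep_j)\omega$ and $\ep_j\downarrow0$. By Dini's theorem, $(w_j-f)_+\to0$ uniformly on $\overline\Omega$. So we may take $\tilde w=w_j/(1+\ep_j)-\eta/2$ with $j$ large.

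\section{Envelopes and the resolvent lift}

For a continuous function $f\geq0$ with compact support, let $P(f)$ be the supremum of all $\omega$-psh functions on $X$ lying below $f$.

\begin{lemma}\label{lem:envelope}
The function $P(f)$ is continuous and $\omega$-psh, and $0\leq P(f)\leq f$. If $f$ is smooth and $D\supset\supp f$ is a bounded open set, then
\begin{equation}\label{eq:envelope}
 \int_X(f-P(f))\,\omega^n\leq\frac n4\,|D|\sup_X|\nabla f|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Put $w=P(f)$. The zero function and the upper semicontinuous regularization of $w$ are competitors, so $w$ is $\omega$-psh and $0\leq w\leq f$. Apply (P4) with $\Omega\supset\supp f$. The function $\max(\tilde w,0)$, extended by zero, is a continuous competitor within $\eta$ of $w$. Hence $w$ is continuous.

Put $T=\sum_{j=0}^{n-1}\omega_w^j\wedge\omega^{n-1-j}$ and $\langle a,b\rangle=\operatorname{Re}\int\sqrt{-1}\partial a\wedge\bar\partial b\wedge T$. By (P2) and integration by parts,
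\[
 \int(f-w)\,\omega^n=\int(f-w)(\omega^n-\omega_w^n)=\langle f-w,w\rangle\leq\tfrac14\langle f,f\rangle .
\]
Now use $\sqrt{-1}\partial f\wedge\bar\partial f\leq|\nabla f|^2\omega$, together with $\int_D\omega\wedge T=n|D|$ from (P1).
\end{proof}

The next lemma produces $\omega$-psh functions that attain their maximum on a large set. The mass count is the one used for rooftop envelopes on compact manifolds by Darvas \cite{Da17}.

\begin{lemma}\label{lem:plateau}
Let $f\geq0$ be continuous with compact support, let $0<\kappa<1$, and let $L>0$. There is a continuous $\omega$-psh function $w$ with $0\leq w\leq\min(\kappa f,L)$ and
\[
 |\{w=L\}|\geq(1-\kappa)^n\,|\{\kappa P(f)\geq L\}| .
\]
\end{lemma}

\begin{proof}
Let $\phi=\kappa P(f)$ and $w=P(\min(\phi,L))$, and let $D\supset\supp f$ be bounded and open. By (P2), the measure $\omega_w^n$ is carried by $\{w=L\}\cup\{w=\phi<L\}$. Apply (P3) to the pairs $w\leq L$ and $w\leq\phi$. With (P1) this gives
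\[
 \int_D\omega_\phi^n=\int_D\omega_w^n\leq|\{w=L\}|+\int_{D\cap\{\phi<L\}}\omega_\phi^n .
\]
Thus $|\{w=L\}|\geq\int_{\{\phi\geq L\}}\omega_\phi^n$. It remains to note that $\omega_\phi=(1-\kappa)\omega+\kappa\omega_{P(f)}$.
\end{proof}

These two lemmas give information only in measure, and they do not use the curvature. Both applications below rest on the following statement, which turns such information into a bound at every point.

\begin{proposition}\label{prop:lift}
Let $U\subset X$ be a bounded open set and let $L,\lambda>0$. Let $w$ be a continuous $\omega$-psh function with $0\leq w\leq L$ on $X$ and $w=0$ on $X\setminus U$. Put $E=\{w=L\}$. Then there is an $\omega$-psh function $\Psi$ on $X$ such that
\begin{equation}\label{eq:lift}
 L\,G_\lambda\one_E\leq\Psi\leq L\,G_\lambda\one_U,\qquad
 \int_{X\setminus U}(e^{\lambda\Psi}-1)\,\omega^n\leq|U| .
\end{equation}
\end{proposition}

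The proof is given in Section~\ref{sec:lift}. We first deduce the main theorems from it.

\section{Complex Hessian comparison}

\begin{lemma}\label{lem:bump}
There is $a=a(n)>0$ with the following property. For each $r>0$ there is a continuous $\omega$-psh function $b_r$ on $X$ with
\[
 0\leq b_r\leq ar^2,\qquad b_r\geq0.99\,ar^2\ \text{ on }B_r,\qquad b_r=0\ \text{ on }X\setminus B_{6r}.
\]
\end{lemma}

\begin{proof}
After scaling the metric we may assume $r=\frac12$. By Lemma~\ref{lem:resolvent}(2), we can fix $\lambda=\lambda(n)$ so that
\begin{equation}\label{eq:tails}
 G_\lambda\one_{X\setminus B_1}\leq\tfrac1{400}\ \text{ on }B_{1/2},\qquad
 G_\lambda\one_{B_{3/2}}\leq\tfrac1{400}\ \text{ on }X\setminus B_2 .
\end{equation}

Let $0<\kappa<\frac12$. Choose a smooth function $0\leq f\leq\kappa^3$, supported in $B_{1+\kappa}$, with $f=\kappa^3$ on $B_1$ and $|\nabla f|\leq2\kappa^2$. By \eqref{eq:envelope}, $\int(f-P(f))\,\omega^n\leq C\kappa^4|B_1|$. Hence
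\[
 |B_1\cap\{P(f)<\kappa^3/2\}|\leq C\kappa|B_1|.
\]
Let $w$ be given by Lemma~\ref{lem:plateau} with $L=\kappa^4/2$, and let $E=\{w=L\}$. Then $E\subset B_{1+\kappa}$ and $|E|\geq(1-C\kappa)|B_1|$. By Bishop--Gromov comparison,
\[
 |B_1\setminus E|\leq|B_{1+\kappa}|-|E|\leq C\kappa|B_1| .
\]
By Lemma~\ref{lem:resolvent}(3), we can now fix $\kappa=\kappa(n)$ so that $G_\lambda\one_{B_1\setminus E}\leq\frac1{400}$ on $B_1$.

Apply Proposition~\ref{prop:lift} with $U=B_{3/2}$. By \eqref{eq:tails}, the lift satisfies
\[
 \Psi\leq L,\qquad \Psi\geq(1-\tfrac1{200})L\ \text{ on }B_{1/2},\qquad
 \Psi\leq\tfrac1{400}L\ \text{ on }X\setminus B_2 .
\]
Let $0\leq f'\leq L$ be continuous, supported in $B_3$, and equal to $L$ on $B_2$. Then $\Psi-L/400\leq f'$, so $P(f')\geq\Psi-L/400$. Take $b_{1/2}=P(f')$ and $a=4L$.
\end{proof}

\begin{theorem}\label{thm:hessian}
There are constants $a_1,a_2>0$, depending only on $n$, and a continuous function $\rho$ on $X$, such that
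\[
 a_1d^2\leq\rho\leq a_2d^2,\qquad \ddc\rho\leq\omega .
\]
\end{theorem}

\begin{proof}
For $j\in\mathbb Z$ let $r_j=6^j$ and $W_j=b_{r_j}-1.01\,ar_j^2$. Thus
\[
 -1.01\,ar_j^2\leq W_j\leq-0.01\,ar_j^2 .
\]
For $x\neq o$ define $W(x)=\max\{W_j(x):d(x)<r_{j+1}\}$. Locally only finitely many indices matter. On the sphere $\{d=r_{j+1}\}$ we have
\[
 W_j=-1.01\,ar_j^2,\qquad W_{j+1}\geq-0.02\,ar_{j+1}^2=-0.72\,ar_j^2 .
\]
So the index $j$ does not realize the maximum near this sphere. It follows that $W$ is continuous and $\omega$-psh on $X\setminus\{o\}$.

Where $r_j\leq d<r_{j+1}$, we have $-1.01\,ar_j^2\leq W\leq-0.01\,ar_j^2$. Hence $-W$ is comparable to $d^2$. Setting $W(o)=0$ gives a continuous extension, which is $\omega$-psh because a point is removable. Take $\rho=-W$.
\end{proof}

\section{Decay of sublevel sets and growth estimates}

\begin{proof}[Proof of Theorem~\ref{thm:sublevel}]
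Scale the metric and normalize $u$ so that $r=\delta=1$ and $M_u(1)=0$. Then $u\leq1+d^2$. With $\rho$ from Theorem~\ref{thm:hessian}, the function
\[
 \phi=\tfrac{a_1}2(u+t)-\rho
\]
is $\omega$-psh and satisfies $\phi\leq\frac{a_1}2(t+1-d^2)$. Applying \eqref{eq:harnack} to $5-u$, we find $C_1=C_1(n)$ with
\begin{equation}\label{eq:half}
 \bigl|\{\phi\geq\tfrac{a_1}2(t-C_1)\}\bigr|\geq\tfrac12|B_1| .
\end{equation}
We may assume $t>C_1$.

Let $K$ be a compact subset of the open set $B_1\cap\{u<-t\}$. It is disjoint from the closed set $\{\phi\geq0\}$. Choose a continuous $\zeta:X\to[0,1]$ with $\zeta=0$ on $K$ and $\zeta=1$ on $\{\phi\geq0\}$, and put
\[
 f=\tfrac{a_1}2\,\zeta\,(t+1-d^2)_+,\qquad U=\{f>0\},\qquad L=\tfrac{a_1}4(t-C_1).
\]
Then $\phi\leq f$, so $\phi\leq P(f)$. Also $K\cap U=\emptyset$ and $|U|\leq(1+t)^n|B_1|$.

Let $w$ be given by Lemma~\ref{lem:plateau} with $\kappa=\frac12$, and let $E=\{w=L\}$. By \eqref{eq:half} and the inequality $w\leq f/2$,
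\[
 |E|\geq2^{-n-1}|B_1|,\qquad E\subset\{f\geq2L\}\subset\{d^2\leq1+C_1\}.
\]
Neither bound depends on $t$. Lemma~\ref{lem:resolvent}(4) therefore gives $G_1\one_E\geq c$ on $B_1$. Proposition~\ref{prop:lift}, with $\lambda=1$, now yields
\[
 (e^{cL}-1)\,|K|\leq|U|\leq(1+t)^n|B_1| .
\]
Since $L$ grows linearly in $t$, the theorem follows by taking the supremum over $K$.
\end{proof}

The following consequence is our substitute for the three-circle theorem of \cite{L16}.

\begin{corollary}\label{cor:circles}
Let $u$ be psh on $X$ and put $m_j=M_u(2^j)$. Suppose that for some $j\in\mathbb Z$ and $\delta>0$, we have $m_{j+l}\leq m_j+\delta l$ for all integers $l\geq1$. Then
\[
 m_{j-l}\geq m_j-C_0\delta l\qquad\text{for all integers }l\geq1,
\]
where $C_0=C_0(n)\geq1$.
\end{corollary}

\begin{proof}
Since $l\leq4^{l-1}$, condition \eqref{eq:growth} holds with $r=2^j$. If $0\leq t<(m_j-m_{j-l})/\delta$, then $B_{2^{j-l}}\subset\{u<m_j-t\delta\}$. Theorem~\ref{thm:sublevel} and Bishop--Gromov comparison give $2^{-2nl}\leq Ce^{-ct}$. Hence $t\leq C_0l$.
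\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(1) Let $\alpha=1/(2C_0)$. Suppose that $u$ is not constant, and normalize $m_0=0$. By the maximum principle, $m_j>0$ for some $j\geq1$. By the growth hypothesis, $m_j/j^\alpha$ attains a positive maximum at some $j\geq1$. For this $j$,
\[
 m_{j+l}\leq m_j(1+l/j)^\alpha\leq m_j+\frac{\alpha m_j}{j}\,l .
\]
Corollary~\ref{cor:circles} with $l=j$ gives $0=m_0\geq m_j-C_0\alpha m_j=m_j/2$, a contradiction.

(2) We may assume $x=o$ and $\gamma(u)<\infty$. Let $\gamma'>\gamma(u)$ and $\delta=\gamma'\log2$. Then $m_j-\delta j$ attains a maximum over $j\geq0$, and Corollary~\ref{cor:circles} applies at that index. Letting $l\to\infty$ gives $\nu(u,o)\leq C_0\gamma'$. For the second assertion take $u=\log|f|$.

(3) We use the Poincar\'e--Siegel argument, as in \cite{M84,N04}. Let $p\leq n$ be the largest integer for which there are $f_1,\dots,f_p\in\cO_P(X)$ whose differentials are independent at some point $x$. If $p=0$ then $\cO_P(X)=\C$, so assume $p\geq1$. By maximality, every $f\in\cO_P(X)$ is a holomorphic function of $f_1,\dots,f_p$ near $x$. By (2), an element of $\cO_k(X)$ is determined by its Taylor polynomial of degree $\lfloor C_0k\rfloor$ in these $p$ variables. Thus
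\[
 \dim\cO_k(X)\leq Ck^p\leq Ck^n\qquad(k\geq1).
\]

The $f_i$ are algebraically independent. Let $\mathbb F=\C(f_1,\dots,f_p)$, and choose $k_0\geq1$ with all $f_i\in\cO_{k_0}(X)$. Suppose that $g_1,\dots,g_N\in\cO_{k_1}(X)$ are linearly independent over $\mathbb F$. Their products with the monomials of degree at most $l$ in the $f_i$ are linearly independent over $\C$. Therefore
\[
 N\binom{l+p}p\leq C(k_1+lk_0)^p .
\]
Letting $l\to\infty$ gives $N\leq Cp!\,k_0^p$. So the $\mathbb F$-span of $\cO_P(X)$ is an integral domain of finite dimension over $\mathbb F$, and hence a field. It is the fraction field of $\cO_P(X)$, which is thus finitely generated of transcendence degree $p$.
\end{proof}

\section{Proof of Proposition~\ref{prop:lift}}\label{sec:lift}

The data $U,w,L,\lambda$ are fixed in this section, and we may assume $U\neq\emptyset$. Let $0<\sigma<\frac12$ and $\ep=\sigma^2$. Let $C_*=C_*(n)$ be the constant in the Laplacian comparison, and choose $R\geq1/\sigma$ with
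\begin{equation}\label{eq:R}
 C_*L/R^2\leq\ep/2 .
\end{equation}
Let $\Omega\Subset X$ be a smooth domain containing the $(R+4)$-neighborhood of $U$.

By (P4), there is a smooth $\omega$-psh function $\tilde w$ with $w-\ep\leq\tilde w\leq w$ on $\overline\Omega$. Let $\chi$ be a smooth convex function on $\R$ with $0\leq\chi'\leq1$ and $(t-\ep)_+\leq\chi(t)\leq t_+$. For $s\in[0,1]$ put
\[
 v_s=\chi\bigl(\tilde w-(1-s)L\bigr).
\]
A dot denotes $\partial/\partial s$. We have
\begin{equation}\label{eq:v}
 0\leq v_s\leq sL\one_U,\qquad v_s\geq sL-2\ep\ \text{ on }E,\qquad 0\leq\dot v_s\leq L .
\end{equation}

For $\Lambda\geq\max(\lambda,1)$, consider the penalized equation
\begin{equation}\label{eq:MA}
 \Bigl((1-\ep)e^{\lambda(v_s-\psi)}+\ep e^{-\Lambda\psi}\Bigr)\,\omega_\psi^n=\omega^n\ \text{ in }\Omega,
 \qquad\psi|_{\partial\Omega}=0 .
\end{equation}
Since $v_s\geq0$, Theorem~\ref{thm:GL} gives a solution $\psi=\psi_s\geq0$. The prescribed volume ratio is strictly increasing in $\psi$. So the solution is unique by the maximum principle, and it is smooth on $\overline\Omega\times[0,1]$ by the implicit function theorem. In particular $\psi_0=0$.

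Write $h=\log(\omega_\psi^n/\omega^n)$. Then $h=-\log(e^{p_1}+e^{p_2})$, where
\[
 p_1=\log(1-\ep)+\lambda(v_s-\psi),\qquad p_2=\log\ep-\Lambda\psi .
\]
Because $e^{-\Lambda\psi}\leq e^{\lambda(v_s-\psi)}$, we have
\begin{equation}\label{eq:h}
 \lambda(\psi-v_s)\leq h\leq\lambda(\psi-v_s)-\log(1-\ep).
\end{equation}
The inequality $\log x\leq x-1$, applied to the eigenvalues of $\omega_\psi$, gives
\begin{equation}\label{eq:amgm}
 \Delta\psi\geq h .
\end{equation}
Finally, put $T=\sum_{j=0}^{n-1}\omega_\psi^j\wedge\omega^{n-1-j}$.

\begin{lemma}\label{lem:apriori}
For all $s$ and $\Lambda$:
\begin{enumerate}
\item $0\leq\psi_s\leq sL\,G_\lambda\one_U\leq sL$;
\item $\int_{\Omega\setminus U}(e^{\lambda\psi_s}-1)\,\omega^n\leq|U|$;
\item $\int_\Omega\sqrt{-1}\partial\psi_s\wedge\bar\partial\psi_s\wedge T\leq\lambda s^2L^2|U|$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:h} and \eqref{eq:amgm}, $(\lambda-\Delta)\psi\leq\lambda v_s$. Extend $v_s$ by zero. The maximum principle gives $\psi\leq G_\lambda v_s$, and (1) follows from \eqref{eq:v}.

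For a smooth function $q$ with $q(0)=0$, integration by parts gives
\begin{equation}\label{eq:parts}
 \int_\Omega q(\psi)(1-e^h)\,\omega^n=\int_\Omega q'(\psi)\sqrt{-1}\partial\psi\wedge\bar\partial\psi\wedge T .
\end{equation}
Take $q(x)=1-e^{-kx}$ and let $k\to\infty$. This shows that $\int_{\{\psi>0\}}(e^h-1)\,\omega^n\leq0$. The integrand is at least $-1$ on $U$, and at least $e^{\lambda\psi}-1$ outside $U$. This proves (2). For (3), take $q(x)=x$ and use $1-e^h\leq\lambda v_s$.
\end{proof}

Let $\Delta_\psi$ and $|\cdot|_\psi$ refer to the metric $\omega_\psi$. Set
\[
 F=\dot\psi,\qquad\theta_i=\frac{e^{p_i}}{e^{p_1}+e^{p_2}},\qquad V=\theta_1\lambda+\theta_2\Lambda>0 .
\]
Differentiating \eqref{eq:MA} shows that $F$ solves the resolvent equation
\begin{equation}\label{eq:F}
 \Delta_\psi F=VF-\theta_1\lambda\dot v_s,\qquad F|_{\partial\Omega}=0 .
\end{equation}
By \eqref{eq:v} and the maximum principle, $0\leq F\leq L$. We now estimate its gradient.

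\begin{lemma}\label{lem:bochner}
On $\overline\Omega$ we have $|\nabla F|_\psi^2\leq\ddot\psi+\max_{\partial\Omega}|\nabla F|_\psi^2$.
\end{lemma}

\begin{proof}
Let $\Gamma=\ddot\psi-|\nabla F|_\psi^2$ and $\xi^i=g_\psi^{i\bar j}F_{\bar j}$. For a smooth function $f(x,s)$ define
\[
 Q(f)=\ddot f-2\operatorname{Re}(\dot f_i\xi^i)+f_{i\bar j}\xi^i\overline{\xi^j}.
\]
This is the Levi form of $(x,\tau)\mapsto f(x,\tau+\bar\tau)$, evaluated on $\partial_\tau-\xi$.

From the definition of $h$,
\[
 \dot h=\Delta_\psi F,\qquad\ddot h=\Delta_\psi\ddot\psi-|F_{i\bar j}|_\psi^2,\qquad
 \Ric(\omega_\psi)=\Ric(\omega)-\ddc h .
\]
The Bochner formula therefore reads
\[
 \Delta_\psi|\nabla F|_\psi^2=|F_{ij}|_\psi^2+|F_{i\bar j}|_\psi^2+2\operatorname{Re}(\dot h_i\xi^i)
 +\bigl(\Ric(\omega)_{i\bar j}-h_{i\bar j}\bigr)\xi^i\overline{\xi^j}.
\]
The mixed Hessian cancels on subtraction, and $\Ric(\omega)\geq0$ gives
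\begin{equation}\label{eq:Gamma}
 \Delta_\psi\Gamma=Q(h)-|F_{ij}|_\psi^2-\Ric(\omega)_{i\bar j}\xi^i\overline{\xi^j}\leq Q(h).
\end{equation}

Next, $Q(\psi)=\Gamma-|\xi|_\omega^2$, while
\[
 Q(v_s)=\chi''\,|L-\tilde w_i\xi^i|^2+\chi'\,\tilde w_{i\bar j}\xi^i\overline{\xi^j}\geq-|\xi|_\omega^2 .
\]
Hence $Q(p_1)\geq-\lambda\Gamma$ and $Q(p_2)\geq-\Lambda\Gamma$. Since $\log(e^{p_1}+e^{p_2})$ is a convex function of $(p_1,p_2)$,
\[
 Q(h)\leq-\theta_1Q(p_1)-\theta_2Q(p_2)\leq V\Gamma .
\]
With \eqref{eq:Gamma}, this gives $\Delta_\psi\Gamma\leq V\Gamma$. So $\Gamma$ has no negative interior minimum. On $\partial\Omega$ we have $\ddot\psi=0$, and the lemma follows.
\end{proof}

The purpose of the penalty is to remove the boundary term.

\begin{lemma}\label{lem:boundary}
For fixed $\sigma$ and $\Omega$,
\[
 \max_{\partial\Omega\times[0,1]}|\nabla F|_\psi\longrightarrow0\qquad\text{as }\Lambda\to\infty .
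\]
\end{lemma}

\begin{proof}
In this proof the constants may depend on $\sigma$, $\Omega$ and the fixed data, but not on $s$ or $\Lambda$.

\emph{Step 1: $\Lambda\psi$ tends to zero far from $U$.} Outside $U$ we have $v_s=0$, so
\[
 \Delta\psi\geq h\geq-\log(1-\ep+\ep e^{-\Lambda\psi})\geq\ep(1-e^{-\Lambda\psi}).
\]
Suppose that $y\in\Omega$, that $B(y,r)\cap U=\emptyset$, and that $\psi\leq m$ on $B(y,r)\cap\Omega$. We claim that
\begin{equation}\label{eq:barrier}
 \ep(1-e^{-\Lambda\psi(y)})\leq C_*m/r^2 .
\end{equation}
We may assume $\psi(y)>0$. The function $\psi-m\,d(y,\cdot)^2/r^2$ is positive at $y$ and nonpositive on the boundary of $B(y,r)\cap\Omega$. So it has an interior maximum at some point $y'$. There $\psi(y')\geq\psi(y)$ and $\Delta\psi(y')\leq C_*m/r^2$, which proves \eqref{eq:barrier}.

Take $(m,r)=(L,R)$. By \eqref{eq:R}, $\Lambda\psi\leq1$ wherever $d(\cdot,U)\geq R$. Then take $(m,r)=(1/\Lambda,1)$. We conclude that
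\begin{equation}\label{eq:small}
 \Lambda\psi\longrightarrow0\quad\text{uniformly on }\bigl(\overline\Omega\cap\{d(\cdot,U)\geq R+1\}\bigr)\times[0,1].
\end{equation}

\emph{Step 2: the metric near $\partial\Omega$.} Fix a smooth collar $N\cong\partial\Omega\times[0,1]$ of $\partial\Omega$ in $\overline\Omega$, contained in $\{d(\cdot,U)>R+2\}$. Let $\tau:N\to[0,1]$ be the collar coordinate, with $\partial\Omega=\{\tau=0\}$, and let $\Sigma=\{\tau=1\}$. We measure H\"older norms by their supremum over unit balls of $\Lambda\omega$. The manifolds with boundary $(N,\Lambda\omega)$ have uniformly bounded geometry as $\Lambda\to\infty$.

Outside $U$, the function $\phi=\Lambda\psi$ solves
\begin{equation}\label{eq:rescaled}
 \log\frac{(\Lambda\omega+\ddc\phi)^n}{(\Lambda\omega)^n}=\Phi(\phi),\qquad
 \Phi(t)=-\log\bigl((1-\ep)e^{-\lambda t/\Lambda}+\ep e^{-t}\bigr).
\end{equation}
Here $\Phi(0)=0$, $\Phi'>0$ and $\ep\leq\Phi'(0)\leq1$. The derivatives of $\Phi$ on $[-1,1]$ are bounded independently of $\Lambda$. By \eqref{eq:small} and Theorem~\ref{thm:savin}, applied on balls centered on $\Sigma$,
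\[
 \|\phi\|_{C^{2,\beta}(\Sigma)}\longrightarrow0 .
\]
Thus the boundary values of $\phi$ on $\partial N$ tend to zero in $C^{2,\beta}$.

The linearization of \eqref{eq:rescaled} at the solution $0$ is $\Delta_{\Lambda\omega}-\Phi'(0)$. By the maximum principle and the Schauder estimates, its Dirichlet problem on $N$ has an inverse $C^\beta(N)\times C^{2,\beta}(\partial N)\to C^{2,\beta}(N)$ with norm bounded independently of $\Lambda$. For large $\Lambda$, the inverse function theorem therefore gives a solution of \eqref{eq:rescaled} on $N$ which has the same boundary values as $\phi$ and tends to zero in $C^{2,\beta}(N)$. Since $\Phi'>0$, the maximum principle identifies it with $\phi$. Hence $\|\phi\|_{C^{2,\beta}(N)}\to0$. In particular, for large $\Lambda$,
\begin{equation}\label{eq:collar}
 \tfrac12\omega\leq\omega_\psi\leq2\omega,\qquad V=\Lambda\Phi'(\phi)\geq\tfrac12\ep\Lambda\qquad\text{on }N .
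\end{equation}

\emph{Step 3: decay of $F$.} On $N$, equation \eqref{eq:F} reads $\Delta_\psi F=VF$. By \eqref{eq:collar}, there is $c_1>0$ such that, for $A=c_1\sqrt\Lambda$ and $\Lambda$ large,
\[
 \Delta_\psi e^{A\tau}\leq C(A^2+A)e^{A\tau}\leq Ve^{A\tau}.
\]
Since $F\leq L$ on $\Sigma$ and $F=0$ on $\partial\Omega$, comparison gives $0\leq F\leq Le^{A(\tau-1)}$ on $N$. So $F\leq Le^{-A/2}$ where $\tau\leq\frac12$. By Step 2, the rescaled equation for $F$ is uniformly elliptic with uniformly H\"older coefficients. The boundary Schauder estimate now gives
\[
 |\nabla F|_\psi\leq C\sqrt\Lambda\,e^{-c_1\sqrt\Lambda/2}\qquad\text{on }\partial\Omega.\qedhere
\]
\end{proof}

By Lemmas~\ref{lem:bochner} and~\ref{lem:boundary}, for each $\sigma$ we can fix $\Lambda$ so large that $\ddot\psi\geq-\sigma$ on $\overline\Omega\times[0,1]$. Then $\psi_s+\sigma s^2/2$ is convex in $s$ and vanishes at $s=0$. Consequently,
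\begin{equation}\label{eq:convex}
 \sigma^{-1}\psi_\sigma\leq\psi_1+\sigma .
\end{equation}
It remains to compare the left side with the linear resolvent.

\begin{lemma}\label{lem:linear}
Let $0\leq\zeta\in C_c^\infty(X)$. There is a constant $C_\zeta$, depending only on $\zeta$ and the fixed data, such that for all small $\sigma$,
\[
 \int\sigma^{-1}\psi_\sigma\,(\lambda-\Delta)\zeta\;\omega^n\geq\lambda L\int_E\zeta\,\omega^n-C_\zeta\sigma .
\]
\end{lemma}

\begin{proof}
For small $\sigma$ we have $\supp\zeta\subset\Omega$. Write $\psi=\psi_\sigma$ and $T=n\omega^{n-1}+\ddc\psi\wedge S$, where
\[
 S=\sum_{j=0}^{n-2}(n-1-j)\,\omega_\psi^j\wedge\omega^{n-2-j}.
\]
Integration by parts gives
\begin{align*}
 \int\zeta(e^h-1)\,\omega^n&=\int\psi\,\ddc\zeta\wedge T\\
 &=\int\psi\,\Delta\zeta\;\omega^n-\int\sqrt{-1}\partial\psi\wedge\bar\partial\psi\wedge\ddc\zeta\wedge S .
\end{align*}
We have $\pm\ddc\zeta\leq C_\zeta\omega$ and $\omega\wedge S\leq nT$. So the last integral is $O(\sigma^2)$ by Lemma~\ref{lem:apriori}(3).

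On the other hand, $|\psi-v_\sigma|\leq\sigma L$ and $\ep=\sigma^2$. Hence \eqref{eq:h} gives $e^h-1\leq\lambda(\psi-v_\sigma)+O(\sigma^2)$. Combining these facts with \eqref{eq:v},
\[
 \int\psi\,(\lambda-\Delta)\zeta\;\omega^n\geq\lambda\int\zeta v_\sigma\,\omega^n-O(\sigma^2)
 \geq\sigma\lambda L\int_E\zeta\,\omega^n-O(\sigma^2).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lift}]
Let $\sigma\to0$. The domains $\Omega$ eventually contain any given compact set. The corresponding functions $\psi_1$ are $\omega$-psh, and both $\psi_1$ and $\sigma^{-1}\psi_\sigma$ take values in $[0,L]$. Along a subsequence, $\psi_1$ therefore converges in $L^1_{\rm loc}$ and almost everywhere to an $\omega$-psh function $\Psi$ on $X$. We may also assume that $\sigma^{-1}\psi_\sigma$, extended by zero, converges weak-$*$ in $L^\infty$ to a function $F_0$.

By Lemma~\ref{lem:linear}, $(\lambda-\Delta)F_0\geq\lambda L\one_E$. Lemma~\ref{lem:resolvent}(1), inequality \eqref{eq:convex} and Lemma~\ref{lem:apriori}(1) now give
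\[
 L\,G_\lambda\one_E\leq F_0\leq\Psi\leq L\,G_\lambda\one_U\qquad\text{almost everywhere}.
\]
The outer terms are continuous, and a quasi-psh function equals its essential upper limit at each point. So the bounds for $\Psi$ hold everywhere. The integral bound in \eqref{eq:lift} follows from Lemma~\ref{lem:apriori}(2) and Fatou's lemma.
\end{proof}

This completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:sublevel}.

\section{Monge--Amp\`ere masses and sub-logarithmic growth}

The exponent $n$ in the dimension estimate gives a quantitative form of Ni's theorem that $(\ddc u)^n=0$ when $\gamma(u)=0$. As in \cite{N98}, the link is the $L^2$ estimate for $\bar\partial$.

\begin{proposition}\label{prop:mass}
Let $v$ be psh on $X$, and smooth and strictly psh on an open set $D$. Then
\[
 \int_D(\ddc v)^n\leq C\gamma(v)^n .
\]
\end{proposition}

\begin{proof}
We may assume $\gamma(v)<\infty$; let $\gamma'>\gamma(v)$. Let $\mathcal H_k$ be the Hilbert space of holomorphic functions with $\int|f|^2e^{-kv}\omega^n<\infty$. The mean value inequality for $|f|^2$ shows that $\mathcal H_k\subset\cO_{k\gamma'/2}(X)$. Let $\mathcal K_k=\sum|f_i|^2e^{-kv}$, where $(f_i)$ is an orthonormal basis of $\mathcal H_k$. By Theorem~\ref{thm:main}(3), for large $k$,
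\[
 \int_X\mathcal K_k\,\omega^n=\dim\mathcal H_k\leq C(k\gamma')^n .
\]

We bound $\mathcal K_k$ from below at a point $x\in D$ by the peak section method of Tian \cite{T90}. Choose coordinates centered at $x$ in which $v=\operatorname{Re}q+|z|^2+O(|z|^3)$, with $q$ a holomorphic polynomial. Let $\zeta$ be a cutoff which equals $1$ near $x$. We take its support inside $D$ and so small that $v\geq\operatorname{Re}q+\frac12|z|^2$ there. Put $g=\zeta e^{kq/2}$. The norm of $\bar\partial g$ in $L^2(e^{-kv}\omega^n)$ is exponentially small in $k$.

The metric $\omega$ is complete. The current $\Ric(\omega)+k\,\ddc v$ is nonnegative on $X$, and dominates $\omega$ near $\supp\zeta$ when $k$ is large. By the H\"ormander--Demailly estimate \cite[Theorem~5.1]{De82}, there is $g'$ with $\bar\partial g'=\bar\partial g$ and exponentially small norm. Since $g'$ is holomorphic near $x$, the mean value inequality on $\{|z|<k^{-1/2}\}$ shows that $|g'|^2e^{-kv}(x)\to0$. Now $|g|^2e^{-kv}(x)=1$, and Laplace's method gives
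\[
 k^n\int|g|^2e^{-kv}\omega^n\longrightarrow C\,\frac{\omega^n}{(\ddc v)^n}(x).
\]
Testing with $g-g'\in\mathcal H_k$, we obtain $\liminf k^{-n}\mathcal K_k\geq c\,(\ddc v)^n/\omega^n$ on $D$. Apply Fatou's lemma and let $\gamma'\downarrow\gamma(v)$.
\end{proof}

\begin{corollary}\label{cor:sublog}
Suppose that $X$ carries $n$ algebraically independent holomorphic functions of polynomial growth. Then every continuous psh function $u$ with $\gamma(u)=0$ is constant.
\end{corollary}

\begin{proof}
By the proof of Theorem~\ref{thm:main}(3), there are $f_1,\dots,f_n\in\cO_P(X)$ such that the set $X^\circ=\{df_1\wedge\dots\wedge df_n\neq0\}$ is nonempty. This set is connected and dense. The function $\varphi=\log(1+\sum|f_i|^2)$ is strictly psh on $X^\circ$, and $\gamma(\varphi)<\infty$.

Let $D\Subset X^\circ$ be open and let $t>0$. By Richberg's theorem \cite{R68}, $u+t\varphi$ is a uniform limit of psh functions on $X$ which are smooth and strictly psh on $D$. Monge--Amp\`ere measures converge weakly under uniform limits, so Proposition~\ref{prop:mass} gives
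\[
 nt^{n-1}\int_D\ddc u\wedge(\ddc\varphi)^{n-1}\leq\int_D\bigl(\ddc(u+t\varphi)\bigr)^n\leq Ct^n\gamma(\varphi)^n .
\]
Letting $t\to0$ shows that $u$ is pluriharmonic on $X^\circ$. The same argument applies to $\log(1+e^u)$. Together these force $du=0$ on $X^\circ$, so $u$ is constant.
\end{proof}

\end{document}
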